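\documentclass{elsart}
\usepackage{amsmath,amssymb,amscd}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\Cat{{\mathcal C}}
\def\DD{{\mathfrak D}}
\def\ga{{\mathfrak a}}
\def\gd{{\mathfrak d}}
\def\gee{{\mathfrak e}}
\def\gl{{\mathfrak g}}
\def\gm{{\mathfrak m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\begin{frontmatter}
\title{Hypertranscendence for Linear Iterative Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a differentially algebraic solution of a linear difference equation of any order, taken with respect to a polarised endomorphism of a projective variety, is an algebraic function unless a finite cover of the endomorphism has a semi-abelian factor. The exception is necessary. On the projective line it consists of the power, Chebyshev and Latt\`es maps. The proof applies a prolongation functor to the derivations of a fibre functor.
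\end{abstract}
\end{frontmatter}

\section{Introduction}
A linear iterative equation for a self-map $\varphi$ of an algebraic variety is an equation
\begin{equation}\label{main}
a_r\cdot(f\circ\varphi^r)+\dots+a_1\cdot(f\circ\varphi)+a_0f=b
\end{equation}
with rational coefficients and $a_r\ne0$. For the shift, the $q$-dilation and the Mahler map of the line, Adamczewski, Dreyfus and Hardouin \cite{ADH} proved that a Laurent series solution is either rational or hypertranscendental, that is, satisfies no algebraic differential equation. The problem considered here is whether such a dichotomy holds for other maps.

We solve it for equations of every order and for polarised endomorphisms in every dimension, in particular for all endomorphisms of $\PP^n$ of degree at least two. All differentially algebraic solutions of all equations~\eqref{main} are algebraic if and only if no finite cover of $\varphi$ has a semi-abelian factor. Consequently, for {\it any} rational map of the line of degree at least two, a Laurent series solution at a non-repelling fixed point is algebraic or hypertranscendental.

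For general rational maps of the line the subject goes back to Ritt \cite{Ritt}, who treated Poincar\'e functions. Becker and Bergweiler \cite{BB} dealt with the equations of Schr\"oder, B\"ottcher and Abel. The closest work to ours is that of Di Vizio, Fernandes and Mishna \cite{DFM}, who treat~\eqref{main} on the line for $r=1$. Equations of higher order were studied for the three maps of \cite{ADH} and, by de Shalit, Hardouin and Roques \cite{dSHR}, for multiplication on elliptic curves. We know of no earlier dichotomy for $r\geqslant2$ and a general rational map, even on the line.

The results \cite{ADH,DFM,dSHR} rely on the parametrised Galois theory of \cite{HS}, which requires a derivation commuting with $\varphi$. The field of rational functions usually has none, and this is the {\it main obstacle}. We use instead the idea of Ovchinnikov \cite{Ov}: differentiation is a functor $M\mapsto M^{(1)}$ on a tensor category, with a natural exact sequence and a Leibniz morphism. In \cite{Ov} a derivation of the scalars is recovered by comparing two actions on a prolongation. We make the same comparison for derivations of the fibre functor. It turns a differentially algebraic solution into a $\varphi$-equivariant flat connection, which we then study by birational geometry.

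Prolongations twisted by a Lie algebra of derivations appear in \cite{GGO}. Our tensor derivations are an infinitesimal form of Katz's intrinsic Galois group \cite{Katz}, and are related to Malgrange's groupoid, computed for rational maps of the line by Casale \cite{Casale}. Equivariant connections for the maps of \cite{ADH} were classified by Sch\"afke and Singer \cite{SS}.

Section~\ref{basic} fixes the terminology. Section~\ref{prol} introduces the prolongation functor and proves the key Lemma~\ref{key}. In Section~\ref{constr} we construct the flat connection. In Section~\ref{hyp} we deduce algebraicity from a hypothesis on such connections, and in Section~\ref{dich}, Theorem~\ref{mainthm}, we determine when the hypothesis holds. Section~\ref{cons} specialises the theorem to projective spaces.

\section{Basic Definitions}\label{basic}
Let $X$ be a normal irreducible complex projective variety of dimension $n\geqslant1$. Let $\varphi:X\to X$ be a {\it polarised} endomorphism: $\varphi^*H\sim qH$ for an ample divisor $H$ and an integer $q\geqslant2$. Then $\varphi$ is finite of degree $q^n$. Put
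$$
K=\C(X),\qquad \sigma=\varphi^*:K\to K,\qquad T=\mathrm{Der}_\C(K).
$$

Suppose that a field $L$ of characteristic zero is algebraic over $\sigma(L)$, where $\sigma$ is an endomorphism of $L$. For each derivation $v$ of $L$ there is then a unique derivation $\sigma v$ with
\begin{equation}\label{transport}
(\sigma v)\circ\sigma=\sigma\circ v.
\end{equation}
The map $v\mapsto\sigma v$ is $\sigma$-semilinear and respects brackets. On $T$ it sends the basis $\partial/\partial x_i$ attached to a transcendence basis to the basis $\partial/\partial(\sigma x_i)$.

\begin{defn}
A {\it solution field} is a field $F\supset K$ with an extension of $\sigma$ and a $K$-linear, bracket-preserving action $\eta\mapsto\nabla_\eta$ of $T$ by derivations, extending the action on $K$. We require the chain rule
\begin{equation}\label{chain}
\nabla_{\sigma\eta}(\sigma f)=\sigma(\nabla_\eta f),
\end{equation}
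and that the common kernel of the $\nabla_\eta$ is $\C$.
\end{defn}

Examples are the fraction field of the completed local ring at a smooth fixed point, and the meromorphic functions on a domain $U\subset X_{\rm reg}$ with $\varphi(U)\subset U$. So is the algebraic closure $\overline K$, with any extension of $\sigma$.

An element $f\in F$ is {\it $\varphi$-finite} if the $\sigma^if$ span a finite-dimensional $K$-space, equivalently if $f$ satisfies an equation~\eqref{main}. It is {\it D-algebraic} if $f$ and all its derivatives generate a field of finite transcendence degree over $K$. For $n=1$ this is the negation of hypertranscendence. By~\eqref{chain}, $\sigma f$ is D-algebraic whenever $f$ is.

A {\it cover} of $(X,\varphi)$ is a finite surjection $\pi:X'\to X$, with $X'$ normal and irreducible, together with an endomorphism $\varphi'$ such that $\pi\varphi'=\varphi\pi$. It is polarised by $\pi^*H$. By normalisation, covers correspond to finite extensions of $K$ equipped with an extension of $\sigma$.

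\begin{defn}\label{exc}
The map $\varphi$ is {\it exceptional} if there are a cover $(X',\varphi')$, a semi-abelian variety $A$, a non-constant rational map $\alpha:X'\dashrightarrow A$ and a morphism $g:A\to A$ with $\alpha\varphi'=g\alpha$.
\end{defn}

\begin{lem}\label{height}
Extend $\sigma$ to $\overline K$. If $y\in\PP^N(\overline K)$ satisfies $\sigma(y)=Cy$ with $C\in\GL_{N+1}(\C)$, then $y\in\PP^N(\C)$. In particular, $K^\sigma=\C$.
\end{lem}
\begin{pf}
Let $y$ be defined over a finite extension $K'$, and let $\pi:X'\to X$ be the normalisation in $K'$. View $y$ as a rational map $X'\dashrightarrow\PP^N$, and let $Y$ be the pull-back of a general hyperplane. The height
$$
h(y)=Y\cdot(\pi^*H)^{n-1}/\deg\pi
$$
does not depend on $K'$, is invariant under $\GL_{N+1}(\C)$, and vanishes only for constant $y$.

Let $\pi'':X''\to X$ be the normalisation in $K\cdot\sigma(K')$. Then $\sigma$ induces a finite map $\psi:X''\to X'$ with $\pi\psi=\varphi\pi''$, and $\deg\psi\cdot\deg\pi=q^n\deg\pi''$. The projection formula gives
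$$
h(\sigma y)=q^{1-n}\,\frac{\deg\psi}{\deg\pi''}\;Y\cdot(\pi^*H)^{n-1}=q\,h(y).
$$
Hence $h(y)=0$.\qed
\end{pf}

\section{The prolongation functor for iterative equations}\label{prol}

\begin{exmp}
Let $R\in\C(t)$. Differentiating the system $Y(R(t))=A(t)Y(t)$ gives
$$
\sigma\begin{pmatrix}Y'\\Y\end{pmatrix}=
\begin{pmatrix}A/R'&A'/R'\\0&A\end{pmatrix}
\begin{pmatrix}Y'\\Y\end{pmatrix}.
$$
The diagonal blocks differ by the factor $1/R'$. Thus, unlike in \cite{Ov}, the prolongation is an extension of a {\it twist} of the system by the system itself.
\end{exmp}

\subsection{Definition}
A {\it $\sigma$-module} is a finite-dimensional $K$-space $M$ with a $\sigma$-semilinear map $\sigma:M\to M$ whose image spans $M$. Equivalently, $K\otimes_{\sigma,K}M\to M$ is bijective. Stable subspaces, quotients and extensions of $\sigma$-modules are $\sigma$-modules. They form a rigid abelian tensor category $\Cat$ in which the endomorphisms of the unit object are $K^\sigma=\C$. The forgetful functor to $K$-spaces is a fibre functor, and $T$ is an object of $\Cat$.

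The operators $K\oplus T$ of order at most one form a $K$-bimodule, with $\eta\cdot c=c\eta+\eta(c)$. Define
$$
M^{(1)}=(K\oplus T)\otimes_KM,\qquad\sigma(P\otimes m)=\sigma P\otimes\sigma m,
$$
and write $m$ for $1\otimes m$. This is a functor on $\Cat$ with a natural exact sequence
\begin{equation}\label{seq}
\begin{CD}0@>>>M@>>>M^{(1)}@>>>T\otimes M@>>>0.\end{CD}
\end{equation}
The Leibniz morphism $\Lambda:(M\otimes N)^{(1)}\to M^{(1)}\otimes N^{(1)}$ is the identity on $M\otimes N$ and satisfies
$$
\Lambda\big(\eta\otimes(m\otimes m')\big)=(\eta\otimes m)\otimes m'+m\otimes(\eta\otimes m').
$$
It is a morphism in $\Cat$.

\begin{defn}
An {\it equivariant connection} is a $\sigma$-module $M$ with a flat connection $\nabla$ such that $\nabla_{\sigma\eta}(\sigma m)=\sigma(\nabla_\eta m)$.
\end{defn}

For such an $M$, the map $\varphi^*M=K\otimes_{\sigma,K}M\to M$ is an isomorphism of connections.

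\subsection{Tensor derivations}
\begin{defn}
A {\it tensor derivation} with symbol $\xi\in T$ is a family of additive maps $D_M:M\to M$, for $M\in\Cat$, commuting with all morphisms of $\Cat$ and satisfying
$$
D_M(cm)=\xi(c)m+cD_Mm,\qquad D_{M\otimes N}=D_M\otimes1+1\otimes D_N.
$$
\end{defn}

Tensor derivations form a $K$-space $\DD$ closed under brackets. Since $M=K\otimes_{\sigma,K}M$, there is a unique operator $(\sigma D)_M$ with symbol $\sigma\xi$ such that $(\sigma D)_M\circ\sigma=\sigma\circ D_M$. By uniqueness, $\sigma D\in\DD$.

\begin{lem}\label{onto}
Every $\xi\in T$ is the symbol of a tensor derivation.
\end{lem}
\begin{pf}
First restrict to the Tannakian subcategory generated by one object. Let $\omega_1$ and $\omega_2$ be the fibre functors over $K[\epsilon]$, $\epsilon^2=0$, obtained from the forgetful functor through the $\C$-algebra maps $c\mapsto c$ and $c\mapsto c+\epsilon\xi(c)$.

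Any two fibre functors are locally isomorphic for the fpqc topology \cite[1.11--1.13]{De}. So the tensor isomorphisms $\omega_2\to\omega_1$ form a torsor under the base change of an algebraic group over $K$. As the characteristic is zero, this torsor is smooth. The identity modulo $\epsilon$ therefore lifts to an isomorphism $m\mapsto m+\epsilon D_Mm$, and $D$ is a tensor derivation of the subcategory with symbol $\xi$.

All such $D$ form a finite-dimensional affine space over $K$, since $D$ is determined on the generator. A filtered inverse limit of non-empty finite-dimensional affine spaces along affine maps is non-empty. This gives a tensor derivation of $\Cat$.\qed
\end{pf}

\begin{lem}\label{key}
For $D\in\DD$ and $\eta\in T$ there is $E\in\DD$ such that, for all $M\in\Cat$ and $m\in M$,
\begin{equation}\label{keyeq}
D_{M^{(1)}}(\eta\otimes m)=(D_T\eta)\otimes m+\eta\otimes D_Mm+E_Mm.
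\end{equation}
\end{lem}
\begin{pf}
Define $E_Mm$ by~\eqref{keyeq}. Since $D$ commutes with the projection in~\eqref{seq}, the element $E_Mm$ lies in $M$. The family $E$ commutes with morphisms because prolongation is a functor.

Let $\xi$ be the symbol of $D$. Using $\eta\otimes cm=c(\eta\otimes m)+\eta(c)m$, and the fact that $D_{M^{(1)}}$ restricts to $D_M$, we find
$$
E_M(cm)=cE_Mm+\big([\xi,\eta]-D_T\eta\big)(c)\,m.
$$
So $E$ has a symbol independent of $M$.

Finally, apply $\Lambda$ to~\eqref{keyeq} for the element $m\otimes m'$ of $M\otimes N$. As $\Lambda$ commutes with $D$, the left side becomes
$$
D\big((\eta\otimes m)\otimes m'+m\otimes(\eta\otimes m')\big).
$$
Expanding by~\eqref{keyeq} for $M$ and $N$, this equals
$$
\Lambda\big((D_T\eta)\otimes(m\otimes m')+\eta\otimes D(m\otimes m')\big)+E_Mm\otimes m'+m\otimes E_Nm'.
$$
Hence $E_{M\otimes N}=E_M\otimes1+1\otimes E_N$.\qed
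\end{pf}

\section{Main result}

\subsection{Constructing a flat connection}\label{constr}
Let $F$ be a solution field and let $M\subset F$ be a $\sigma$-module spanned by D-algebraic elements. Put $M_0=M$, and let $M_{j+1}$ be the image of the evaluation map
\begin{equation}\label{ev}
M_j^{(1)}\to F,\qquad m\mapsto m,\quad\eta\otimes m\mapsto\nabla_\eta m.
\end{equation}
By~\eqref{chain} this map commutes with $\sigma$, so every $M_j$ is a $\sigma$-module.

The field $L$ generated over $K$ by all the $M_j$ has finite transcendence degree. Choose $j$ such that $L$ is algebraic over $K(M_j)$. Each $\nabla_\eta$ maps $K(M_j)$ into its algebraic extension $K(M_{j+1})$, and therefore preserves the latter. Thus
$$
L=K(N),\qquad N=M_{j+1}.
$$
In particular $L=K\cdot\sigma(L)$ is algebraic over $\sigma(L)$, so~\eqref{transport} applies to $L$.

The union $S$ of all $\sigma$-modules contained in $L$ is a $K$-algebra with fraction field $L$. Inclusions and multiplication maps are morphisms of $\Cat$. Hence every $D\in\DD$ defines a derivation of $S$, and so of $L$. Let $\gd$ be the $K$-space of derivations of $L$ obtained in this way. Its elements preserve $M$. Put
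$$
\gee=\gd+\nabla_T,\qquad
\gl=\{v\in\gee: v(K)=0\},\qquad
\ga=\gl\cap\gd.
$$
For $\eta\in T$, Lemma~\ref{onto} provides $D_\eta\in\gd$ with symbol $\eta$, unique modulo $\ga$. Define
$$
\theta:T\to\gl/\ga,\qquad\theta(\eta)=\nabla_\eta-D_\eta .
$$

\begin{prop}\label{algebroid}
The space $\gee$ is closed under brackets. With the operators $[\nabla_\eta,\,\cdot\,]$, the space $\gl$ is an equivariant connection, and $\ga$ is a $\sigma$-submodule of it. The map $\theta$ is a surjective morphism of $\sigma$-modules. If $\theta(\eta)=0$, then $\nabla_\eta M\subset M$.
\end{prop}
\begin{pf}
Evaluation~\eqref{ev} is a morphism of $\Cat$, so it commutes with tensor derivations. Applying it to~\eqref{keyeq} gives, on each $M_j$ and hence on $L$,
$$
[D,\nabla_\eta]=\nabla_{D_T\eta}+E.
$$
Since $\gd$ and $\nabla_T$ are closed under brackets, so is $\gee$.

The operation~\eqref{transport} preserves $\gd$ and sends $\nabla_\eta$ to $\nabla_{\sigma\eta}$. It therefore preserves $\gl$ and $\ga$. Restriction to $N$ embeds $\gl$ into $\Hom_K(N,M_{j+2})$, compatibly with $\sigma$. Thus $\gl$ is finite-dimensional, and $\gl$ and $\ga$ are $\sigma$-modules.

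For $v\in\gl$, the bracket $[\nabla_\eta,v]$ lies in $\gl$, is $K$-linear in $\eta$, and satisfies the Leibniz rule in $v$. This connection is flat by the Jacobi identity, and equivariant because $\sigma$ respects brackets.

The map $\theta$ is $K$-linear and commutes with $\sigma$. It is onto because an element $\nabla_\eta-D$ of $\gee$ kills $K$ exactly when $D$ has symbol $\eta$. If $\theta(\eta)=0$, then $\nabla_\eta\in\gd$, so $\nabla_\eta$ preserves $M$.\qed
\end{pf}

\subsection{A hypothesis on equivariant connections}\label{hyp}
Throughout this subsection we assume:
\begin{quote}
(H) Every equivariant connection has a basis of horizontal sections over $\overline K$.
\end{quote}

\begin{lem}\label{stable}
Every $\sigma$-submodule of an equivariant connection is stable under $\nabla$. A $\sigma$-module carries at most one equivariant connection.
\end{lem}
\begin{pf}
Let $P$ be an equivariant connection. The horizontal sections of $\overline K\otimes P$ form a $\C$-space on which $\sigma$ acts by a linear automorphism. In a horizontal basis, the Pl\"ucker point $y$ of a $\sigma$-submodule therefore satisfies $\sigma(y)=Cy$ with $C$ constant and invertible. By Lemma~\ref{height}, $y$ is constant. So the submodule is spanned over $\overline K$ by horizontal sections, and is stable under $\nabla$.

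For the second statement, apply the first to the diagonal of $(P,\nabla)\oplus(P,\nabla')$.\qed
\end{pf}

\begin{prop}\label{alg}
A $\sigma$-module $M\subset F$ spanned by D-algebraic elements is stable under all $\nabla_\eta$. Every $\varphi$-finite D-algebraic element of $F$ is algebraic over $K$.
\end{prop}
\begin{pf}
We show that $\theta=0$. By Lemma~\ref{stable}, $[\nabla_T,\ga]\subset\ga$. Also $[\gd,\ga]\subset\ga$, so $\ga$ is an ideal of $\gee$. Put $Q=\gl/\ga$.

The maps $\eta\mapsto\nabla_\eta$ and $\eta\mapsto D_\eta$ from $T$ to $\gee/\ga$ are $K$-linear, preserve brackets and commute with $\sigma$. Hence $[\nabla_\eta,\,\cdot\,]$ and $[D_\eta,\,\cdot\,]$ are two equivariant connections on $Q$. They coincide by Lemma~\ref{stable}, so $[\theta(\eta),Q]=0$.

Substituting $D_\eta=\nabla_\eta-\theta(\eta)$ in $[D_\eta,D_\zeta]=D_{[\eta,\zeta]}$ now gives
$$
[\nabla_\eta,\theta(\zeta)]-[\nabla_\zeta,\theta(\eta)]-\theta([\eta,\zeta])=0.
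$$
Consequently the rules $\sigma e=e$ and $\nabla_\eta e=\theta(\eta)$ make $Q\oplus Ke$ an equivariant connection. The line $Ke$ is a $\sigma$-submodule, so it is stable under $\nabla$. Thus $\theta=0$, and $M$ is stable by Proposition~\ref{algebroid}.

It follows that $M$ is itself an equivariant connection. Let $f_1,\dots,f_s$ be a basis of $M$. By (H) there is $(w_{ij})\in\GL_s(\overline K)$ such that the elements $\sum_jw_{ij}f_j$ of $\overline F$ are constants. The constants of $\overline F$ are $\C$, so the $f_j$ are algebraic over $K$.

Now let $f$ be $\varphi$-finite and D-algebraic. The spaces $\sum_{i\geqslant k}K\sigma^if$ decrease with $k$, and stabilise at a $\sigma$-module spanned by D-algebraic elements. So some $\sigma^kf$ is algebraic over $K$, and hence over $\sigma^k(K)$. As $\sigma$ is injective, $f$ is algebraic over $K$.\qed
\end{pf}

\subsection{The dichotomy}\label{dich}
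We use the following published results.
\begin{enumerate}
\item[(a)] Along each prime divisor, a flat connection has a Poincar\'e--Katz rank. This non-negative rational number vanishes exactly when the connection is regular along the divisor. Under a finite pull-back it is multiplied by the ramification index \cite{ABC}.
\item[(b)] A polarised endomorphism of a normal projective variety descends to an endomorphism $g$ of a model $Y$ of the base of its maximal rationally connected fibration. There is a finite surjection from an abelian variety onto $Y$ to which $g$ lifts \cite[Proposition 1.6]{MZ}.
\item[(c)] There is $J=J(n)$ such that every finite group of birational transformations of a rationally connected complex $n$-fold has a normal abelian subgroup of index at most $J$ \cite{PS,Bi}.
\item[(d)] A smooth variety $U$ has a quasi-Albanese morphism $\alpha:U\to A$. It is universal among morphisms to semi-abelian varieties and induces an isomorphism on $H^1(\,\cdot\,,\Q)$ \cite{Ii,Fu}.
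\end{enumerate}

\begin{thm}\label{mainthm}
For a polarised endomorphism $\varphi$ the following are equivalent:
\begin{enumerate}
\item $\varphi$ is not exceptional;
\item hypothesis {\rm(H)} holds;
\item in every solution field, every D-algebraic solution of every equation~\eqref{main} is algebraic over $K$.
\end{enumerate}
\end{thm}
\begin{pf}
Proposition~\ref{alg} gives (2)$\Rightarrow$(3).

{\bf (3)$\Rightarrow$(1).} Suppose that $\varphi$ is exceptional, with $X',\varphi',\alpha,g$ as in Definition~\ref{exc}, and put $K'=\C(X')$. The map $g$ is a homomorphism followed by a translation. So the pull-backs under $\alpha$ of the invariant $1$-forms make up a non-zero finite-dimensional space of closed forms, stable under $\varphi'^*$. Choose an eigenform $\beta\ne0$, with $\varphi'^*\beta=\lambda\beta$. Then $\lambda\neq0$.

If $\beta=dh$ with $h\in K'$, then $\sigma h=\lambda h+c$ with $c\in\C$, and Lemma~\ref{height} makes $h$ constant. So $\beta$ is not exact. Adjoin an indeterminate $y$ with
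$$
\nabla_\eta y=\beta(\eta),\qquad\sigma y=\lambda y.
$$
Since $\beta$ is closed and not exact, $K'(y)$ is a differential field with constants $\C$, and~\eqref{chain} holds. The element $y$ contradicts (3).

{\bf (1)$\Rightarrow$(2).} Assume that $\varphi$ is not exceptional, and let $P$ be an equivariant connection of rank $s$. We proceed in four steps.

{\it Step 1: $P$ is regular.} Let $I$ be the effective $\Q$-divisor on $X$ whose coefficients are the Poincar\'e--Katz ranks of $P$. By (a) and the isomorphism $\varphi^*P\cong P$, we have $\varphi^*I=I$. Since
$$
\varphi^*I\cdot H^{n-1}=q\,I\cdot H^{n-1},
$$
it follows that $I=0$.

It now suffices to prove that the monodromy group of $P$ is finite. Indeed, on the normalisation of $X$ in the corresponding finite extension, the horizontal sections are then single-valued. They are meromorphic at the general point of every prime divisor by regularity, hence meromorphic everywhere by normality, and hence rational.

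{\it Step 2: covers.} Choose a Zariski open set $U\subset X_{\rm reg}$ on which $P$ is a vector bundle with connection. Choose a Zariski open set $U_1\subset U\cap\varphi^{-1}(U)$ over which $\varphi^*P\cong P$ is an isomorphism of bundles. Let $\rho:\pi_1(U)\to\GL_s(\C)$ be the monodromy, with finitely generated image $\Gamma$. After joining the base point to its image by a path, we obtain $C\in\GL_s(\C)$ with
$$
\rho(\varphi_*\gamma)=C\rho(\gamma)C^{-1},\qquad\gamma\in\pi_1(U_1).
$$
As $\pi_1(U_1)\to\pi_1(U)$ is onto, $C\Gamma C^{-1}\subset\Gamma$.

Let $\Gamma_1\subset\Gamma$ be a normal subgroup of finite index with $C\Gamma_1C^{-1}\subset\Gamma_1$. By the lifting criterion, $\varphi:U_1\to U$ lifts to the coverings defined by $\Gamma_1$. By the Riemann existence theorem, we get a cover of $(X,\varphi)$ that is Galois over $X$ with group $\Gamma/\Gamma_1$.

Every cover $(X_1,\varphi_1)$ is rationally connected. Otherwise (b) gives a base $Y$ of positive dimension and an abelian variety $A\to Y$ to which the induced map lifts. Since $\C(Y)$ is algebraically closed in $\C(X_1)$, the ring
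$$
\C(X_1)\otimes_{\C(Y)}\C(A)
$$
is a field, and $\sigma$ extends to it. The resulting cover maps dominantly and equivariantly to $A$, contrary to (1).

{\it Step 3: $\Gamma$ is virtually abelian.} Choose a finitely generated subring $R\subset\C$ such that $\Gamma$ and $C$ lie in $\GL_s(R)$. For a maximal ideal $\gm\subset R$, the field $R/\gm$ is finite, and Step 2 applies to the kernel of $\Gamma\to\GL_s(R/\gm)$. So the image of $\Gamma$ modulo $\gm$ acts faithfully on a rationally connected $n$-fold.

By (c), that image satisfies the identity $[a^k,b^k]=1$ with $k=J!$. The maximal ideals of $R$ intersect in zero, so the identity holds in $\Gamma$, and hence in its Zariski closure $G$. The $k$-th powers are dense in $G^\circ$, so $G^\circ$ is commutative.

{\it Step 4: $\Gamma$ is finite.} Suppose not. Then $\Gamma'=\Gamma\cap G^\circ$ is an infinite finitely generated abelian group with $C\Gamma'C^{-1}\subset\Gamma'$. Let $(X',\varphi')$ be the corresponding cover and $U'$ the preimage of $U$. The space
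$$
B=\Hom(\Gamma',\Q)\subset H^1(U',\Q)
$$
is non-zero. After restriction to the preimage of $U_1$, the map $\varphi'^*$ acts on $B$ through conjugation by $C$. This conjugation is injective on $\Gamma'$, so its image has finite index and $\varphi'^*$ is bijective on $B$.

For a prime divisor $\Delta\subset X'$, let $\gamma_\Delta$ be a small loop around its general point and $e_\Delta$ the ramification index of $\varphi'$ along it. Then
$$
(\varphi'^*b)(\gamma_\Delta)=e_\Delta\,b(\gamma_{\varphi'(\Delta)}),\qquad b\in B.
$$
Let $Z$ be the union of the finitely many $\Delta$ such that $b(\gamma_\Delta)\ne0$ for some $b\in B$. The formula shows that $\Delta\subset Z$ if and only if $\varphi'(\Delta)\subset Z$.

The classes in $B$ extend to $V=X'_{\rm reg}\setminus Z$. Hence the quasi-Albanese morphism $\alpha:V\to A$ is non-constant by (d). The composite $\alpha\varphi'$ is defined on $V$ outside a subset of codimension at least two. By Weil's extension theorem for rational maps from smooth varieties to algebraic groups, it extends to $V$. The universal property gives $g:A\to A$ with $\alpha\varphi'=g\alpha$. So $\varphi$ is exceptional, a contradiction.\qed
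\end{pf}

\subsection{Projective spaces}\label{cons}
\begin{cor}\label{line}
Let $R\in\C(t)$ have degree $d\geqslant2$ and $R(0)=0$. Let $f\in\C((t))$ satisfy an equation~\eqref{main} of any order with $\varphi=R$. Assume one of the following:
\begin{enumerate}
\item $R$ is not conjugate to $t^{\pm d}$, to a Chebyshev polynomial or its negative, or to a Latt\`es map;
\item $|R'(0)|\leqslant1$.
\end{enumerate}
Then $f$ is algebraic over $\C(t)$ or hypertranscendental.
\end{cor}
\begin{pf}
Suppose that $R$ is exceptional. The curve $X'$ has an endomorphism of degree $d$, so its genus is at most one. In genus one, $R$ is a Latt\`es map by definition.

In genus zero, let $Z$ be the finite set where $\alpha$ is undefined. It has at least two points, since morphisms from the affine line to $A$ are constant. The identity $\alpha\varphi'=g\alpha$ gives $\varphi'^{-1}(Z)\subset Z$, so $\varphi'$ is conjugate to $z^{\pm d}$. A finite quotient of such a map is conjugate to a power map or to $\pm$ a Chebyshev polynomial \cite[Section 3]{Mi}. Thus case (1) follows from Theorem~\ref{mainthm}.

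In case (2) we may assume that $R$ is one of the maps listed in (1). Their fixed points are repelling, except for the totally ramified fixed points of $z^d$ and of $\pm$ the Chebyshev polynomials \cite{Mi}. At such a point, a rational substitution $t=t(x)$ with $t(0)=0$ turns~\eqref{main} into a Mahler equation for $f(t(x))\in\C((x))$. In the Chebyshev case one uses $z=x+x^{-1}$ and rescales $x$. By \cite{ADH}, $f(t(x))$ is rational or hypertranscendental.\qed
\end{pf}

Some hypothesis is needed here: $f=\log(1+t)$ satisfies $f\circ R=d\cdot f$ for $R=(1+t)^d-1$.

\begin{cor}
Let $\varphi$ be an endomorphism of $\PP^n$ of degree at least two, with $n\geqslant2$, that has no periodic hypersurface. Then every D-algebraic solution of an equation~\eqref{main} with $a_0\ne0$ is rational.
\end{cor}
\begin{pf}
Let $P$ be an equivariant connection. Consider the finite set of prime divisors along which $P$ is irregular or has non-trivial local monodromy. Since $\varphi^*P\cong P$, this set is mapped into itself by $\varphi$. It contains no periodic divisor, so it is empty. As $\PP^n$ is simply connected, $P$ has a horizontal basis over $K$. In particular (H) holds.

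Because $a_0\ne0$, the elements $1,f,\dots,\sigma^{r-1}f$ span a $\sigma$-module. The proof of Proposition~\ref{alg} applies to it with $(w_{ij})\in\GL_s(K)$, and gives $f\in K$.\qed
\end{pf}

By Fakhruddin \cite{Fa}, the hypothesis of this corollary holds when the coefficients of $\varphi$ are algebraically independent over $\Q$.

\begin{rem}
If $\varphi$ is not exceptional, Theorem~\ref{mainthm} and Lemma~\ref{height} show that no non-constant solution of Schr\"oder's equation $f\circ\varphi=\lambda f$ or of Abel's equation $f\circ\varphi=f+1$ is D-algebraic. This extends the corresponding results of \cite{Ritt,BB} to all dimensions.

We do not list the D-algebraic solutions for exceptional maps. For $n>1$, an element that is not D-algebraic may still satisfy an individual partial differential equation.
\end{rem}

\begin{thebibliography}{99}
\bibitem{ADH} B. Adamczewski, T. Dreyfus, C. Hardouin, Hypertranscendence and linear difference equations, J. Amer. Math. Soc. 34 (2021).
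\bibitem{ABC} Y. Andr\'e, F. Baldassarri, M. Cailotto, De Rham Cohomology of Differential Modules on Algebraic Varieties, 2nd ed., Birkh\"auser, 2020.
\bibitem{BB} P.-G. Becker, W. Bergweiler, Hypertranscendency of conjugacies in complex dynamics, Math. Ann. 301 (1995).
\bibitem{Bi} C. Birkar, Singularities of linear systems and boundedness of Fano varieties, Ann. of Math. 193 (2021).
\bibitem{Casale} G. Casale, Enveloppe galoisienne d'une application rationnelle de $\PP^1$, Publ. Mat. 50 (2006).
\bibitem{De} P. Deligne, Cat\'egories tannakiennes, in: The Grothendieck Festschrift II, Birkh\"auser, 1990.
\bibitem{dSHR} E. de Shalit, C. Hardouin, J. Roques, Hypertranscendence and $q$-difference equations over elliptic function fields, preprint, 2024.
\bibitem{DFM} L. Di Vizio, G. Fernandes, M. Mishna, Inhomogeneous order 1 iterative functional equations with applications to combinatorics, preprint, 2023.
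\bibitem{Fa} N. Fakhruddin, The algebraic dynamics of generic endomorphisms of $\PP^n$, Algebra Number Theory 8 (2014).
\bibitem{Fu} O. Fujino, On quasi-Albanese maps, preprint.
\bibitem{GGO} H. Gillet, S. Gorchinskiy, A. Ovchinnikov, Parameterized Picard--Vessiot extensions and Atiyah extensions, Adv. Math. 238 (2013).
\bibitem{HS} C. Hardouin, M. F. Singer, Differential Galois theory of linear difference equations, Math. Ann. 342 (2008).
\bibitem{Ii} S. Iitaka, Logarithmic forms of algebraic varieties, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 23 (1976).
\bibitem{Katz} N. Katz, A conjecture in the arithmetic theory of differential equations, Bull. Soc. Math. France 110 (1982).
\bibitem{MZ} S. Meng, D.-Q. Zhang, Building blocks of polarized endomorphisms of normal projective varieties, Adv. Math. 325 (2018).
\bibitem{Mi} J. Milnor, On Latt\`es maps, in: Dynamics on the Riemann Sphere, Eur. Math. Soc., 2006.
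\bibitem{Ov} A. Ovchinnikov, Differential Tannakian categories, J. Algebra 321 (2009).
\bibitem{PS} Yu. Prokhorov, C. Shramov, Jordan property for Cremona groups, Amer. J. Math. 138 (2016).
\bibitem{Ritt} J. F. Ritt, Transcendental transcendency of certain functions of Poincar\'e, Math. Ann. 95 (1926).
\bibitem{SS} R. Sch\"afke, M. F. Singer, Consistent systems of linear differential and difference equations, J. Eur. Math. Soc. 21 (2019).
\end{thebibliography}

\end{document}
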